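\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,pifont}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\newcommand{\ii}{{\rm i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar\varepsilon}
\newcommand{\pt}{\partial_\theta}
\newcommand{\app}{\mathrm{app}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Desingularization of time-periodic vortex motion:\\ every orbit of one vortex and normal orbits of $N$ vortices}
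\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct time-periodic concentrated vortex patches for the two-dimensional Euler equations. We show that every periodic orbit of a single point vortex in a simply connected bounded domain is followed for all time, at every small scale, by a patch with the same period and an analytic boundary. This removes both non-degeneracy hypotheses, and the Cantor set of energy levels, from a theorem of Hassainia, Hmidi and Roulley. The result is a case of a theorem for any number of vortices with arbitrary circulations, which applies to all periodic or relative periodic orbits satisfying the classical normality condition. That condition is automatic in integrable situations, such as unequal leapfrogging pairs and three vortices in the plane. The proof is a Newton scheme for a Lagrangian parametrization of the boundaries, with multipliers that are eliminated by conservation laws.
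\end{abstract}

\tableofcontents

\section{Introduction}

We consider an ideal incompressible fluid in a planar domain $\D$ with Green function $G$. Its vorticity solves
\begin{equation}\label{euler}
\partial_t\omega+\nabla^\perp\psi\cdot\nabla\omega=0,\qquad \psi(t,x)=\int_\D G(x,y)\,\omega(t,y)\,dy,\qquad G(x,y)=\tfrac1{2\pi}\log|x-y|+K(x,y).
\end{equation}
When $\omega$ concentrates at $N$ points $\xi_1,\dots,\xi_N$ with circulations $\Gamma_k\neq0$, the limiting dynamics is the point vortex system
\begin{equation}\label{pv}
\Gamma_k\dot\xi_k=\nabla^\perp_{\xi_k}H(\xi),\qquad H(\xi)\triangleq\sum_{k<k'}\Gamma_k\Gamma_{k'}G(\xi_k,\xi_{k'})+\frac12\sum_k\Gamma_k^2K(\xi_k,\xi_k).
\end{equation}
On a finite time interval, any collision-free solution of \eqref{pv} is a limit of solutions of \eqref{euler}; see Marchioro and Pulvirenti \cite{MP} and D\'avila, del Pino, Musso and Wei \cite{DDMW}. For equilibria and relative equilibria one can build steady or rigidly moving patches, as in Turkington \cite{Tu}, Hmidi and Mateu \cite{HM}, and Hassainia and Wheeler \cite{HW}.

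Whether the other periodic orbits of \eqref{pv} come from periodic Euler flows is a question raised, for instance, in \cite{BS}. It is a small divisor problem, because the fast rotation inside each core can resonate with the slow motion of the centers. The first answer is due to Hassainia, Hmidi and Masmoudi \cite{HHM}, for most leapfrogging orbits of two symmetric pairs of equal strength. Leapfrogging rings \cite{GHH} and oscillations of translating dipoles \cite{FHM} have been treated since then; we refer to \cite{Ga} for a survey.

The work closest to ours is that of Hassainia, Hmidi and Roulley \cite{HHR}. They consider one vortex of circulation $\pi$ in a simply connected bounded domain, and a family of orbits $\xi_\lambda$ of period $\mathtt T(\lambda)$, indexed by the energy $\lambda\in[\lambda_*,\lambda^*]$. They assume that $\mathtt T'$ does not vanish, and that $1$ is not an eigenvalue of the monodromy of a certain periodic matrix $\mathbb A_\lambda$. Their theorem gives, for small $\eps$, a periodic patch of size $\eps$ for each $\lambda$ in a Cantor set of asymptotically full measure. It does not say whether a given orbit can be desingularized. Our first result is that every orbit can.

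\begin{theorem}\label{thmA}
Let $\D$ be a simply connected bounded domain, and let $\xi$ be any non-constant $\mathtt T$-periodic orbit of a single vortex of circulation $\pi$. There exist $\eps_0,C>0$ such that, for every $\eps\in(0,\eps_0)$, equation \eqref{euler} has a solution
$$\omega(t)=\kappa_\eps\mathbf 1_{\xi(t)+\eps O_t},\qquad O_{t+\mathtt T}=O_t,\qquad|\eps^2\kappa_\eps-1|\leqslant C\eps^2 ,$$
where $\partial O_t$ is an analytic curve at $C^1$-distance at most $C\eps^2$ from the unit circle. One can take $\kappa_\eps=\eps^{-2}$ for all $\eps$ in a set $\mathscr E$ with $|(0,\eps)\setminus\mathscr E|\leqslant C\eps^2$.
\end{theorem}

If the height and the area are both prescribed, we obtain the statement of \cite{HHR} with its two hypotheses deleted.

\begin{theorem}\label{thmB}
Let $\D$ be a simply connected bounded domain, and let $(\xi_\lambda)_{\lambda\in[\lambda_*,\lambda^*]}$ be any continuous family of non-constant periodic orbits of a vortex of circulation $\pi$, indexed by the energy. For small $\eps$ there are sets $\mathscr C_\eps\subset[\lambda_*,\lambda^*]$, with $|\mathscr C_\eps|\to\lambda^*-\lambda_*$ as $\eps\to0$, such that for $\lambda\in\mathscr C_\eps$ equation \eqref{euler} has a $\mathtt T(\lambda)$-periodic solution $\eps^{-2}\mathbf 1_{\xi_\lambda(t)+\eps O_t}$. Here $|O_t|=\pi$, and $\partial O_t$ is analytic and at $C^1$-distance at most $\eps$ from the unit circle. If $\mathtt T'$ does not vanish, the excluded set has measure $O(\eps)$.
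\end{theorem}

Both theorems come from a result on $N$ vortices. We give its simplest form here; the version with moving frames is Theorem \ref{main}.

\begin{theorem}\label{thmC}
Let $\xi$ be a non-constant $\mathtt T$-periodic solution of \eqref{pv}. Assume that the only $\mathtt T$-periodic solutions $\eta$ of the variational equation with $dH(\xi)\eta=0$ are the multiples of $\dot\xi$. Then, for every small $\eps$, equation \eqref{euler} has a $\mathtt T$-periodic solution
$$\omega(t)=\sum_{k=1}^N\kappa_k\mathbf 1_{\xi_k(t)+\eps O_k(t)},\qquad\pi\eps^2\kappa_k=\Gamma_k+O(\eps^2),$$
where each $\partial O_k(t)$ is analytic and at $C^1$-distance $O(\eps^2)$ from the unit circle.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The hypothesis of Theorem \ref{thmC} is the usual one for continuing a periodic orbit of a conservative system, and such orbits are called \emph{normal} \cite{SM,MA}. It holds whenever the Floquet multiplier $1$ has algebraic multiplicity two. It always holds for $N=1$. Its relative version holds for two vortices in a disc or a half-plane, and it covers three vortices in the plane; see Corollary \ref{integrable}. We know of no earlier result for general non-rigid periodic orbits with $N\geqslant2$.
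\item No regularity or convexity of $\D$ is needed. In particular, the regular polygons and the exceptional ellipses and rectangles left out by the criterion of \cite{HHR} are covered.
\item On the spatial modes $\pm1$, we find that the linearized contour equation is, to leading order, the variational equation of \eqref{pv}; see Lemma \ref{blocks}. Since \eqref{pv} is autonomous, its monodromy always has the eigenvalue $1$. In terms of the Robin function $\mathcal R$, its off-diagonal entry is $-\frac\ii2\partial_z^2\mathcal R$, whereas that of $\mathbb A_\lambda$ is $\frac\ii4(\partial_z\mathcal R)^2$. We could not reconcile the two computations, and we use no result of \cite{HHR}.
\item Small divisors are still present. They are the reason for the correction of the height in Theorem \ref{thmA}, and we do not know whether $\kappa_\eps=\eps^{-2}$ is possible for every $\eps$. We also leave open the case of non-normal orbits when $N\geqslant2$, and that of smooth vorticity.
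\end{enumerate}
\end{remark}

We now describe the steps of the proof.

\medskip
\ding{202} \textit{Lagrangian contour equation.} We parametrize each boundary so that the fluid particles move at a constant speed $\Omega_k$ in the parameter. The linearized equation is then triangular, with a transport part that already has constant coefficients. This adapts to contour dynamics the parametrization method of \cite{LGJV}, and it replaces the straightening of the transport operator in \cite{HHM,HHR}.

\medskip
\ding{203} \textit{Multipliers.} We add finitely many artificial terms to the velocity. Those that compensate for the symmetries vanish by conservation laws, as in the finite-dimensional theory \cite{SM,MA}. An artificial rotation keeps $\Omega_k$ fixed during the iteration, in the manner of the counterterms of Moser and Herman \cite{Mo,Fe}.

\medskip
\ding{204} \textit{Approximate solution and approximate inverse.} We solve the equation to any order in $\eps$ without meeting small divisors, so that polynomial losses in $\eps$ become harmless. The divisors cost only spatial derivatives, and these are recovered from the spatial smoothing of the remainder. Starting from an improved approximation, and this use of smoothing, are both ideas of \cite{HHM}.

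\medskip
\ding{205} \textit{Newton scheme and measure estimate.} We run a Newton scheme with an approximate inverse \cite{Ze} in analytic norms. The parameter that moves the frequencies is the size $\eps$ of the cores, and so no energy level has to be discarded.

\section{Motion of point vortices}

\subsection{Green functions and moving frames}

We identify $\R^2$ with $\C$ and write $a\cdot b=\Re(\bar ab)$, $a\wedge b=\Im(\bar ab)=(\ii a)\cdot b$ and $\nabla^\perp=\ii\nabla$. Throughout, $\D$ is an open set and $G$ has the form in \eqref{euler}, where
\begin{center}
$K$ is real analytic on $\D\times\D$, symmetric, and harmonic in each variable.
\end{center}
This includes the plane, every other simply connected domain, and multiply connected domains with their hydrodynamic Green function \cite{Lin}. We set $G_{kk'}\triangleq G$ for $k\neq k'$ and $G_{kk}\triangleq K$.

To treat relative periodic orbits, we fix functions $q=(q_1,\dots,q_m)$ of one of the following types:
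\begin{itemize}
\item $m=0$;
\item $m=1$, and $q_1$ is either $\frac12|x|^2$ or a non-zero linear form;
\item $m=2$, $q=(x_1,x_2)$ and $\sum_k\Gamma_k=0$.
\end{itemize}
We assume that the rigid motions generated by the fields $\nabla^\perp q_i$ preserve $\D$ and $K$. For $\beta\in\R^m$, the Euler equations in the frame moving with velocity $-\nabla^\perp(\beta\cdot q)$ read
\begin{equation}\label{eulerb}
\partial_t\omega+\nabla^\perp(\psi+\beta\cdot q)\cdot\nabla\omega=0 .
\end{equation}
We put $\beta_*\triangleq\frac12\Delta(\beta\cdot q)$, which is a constant.

\subsection{Hamiltonian structure and periodic orbits}

Let $Q_0\triangleq H$ and $Q_i(\xi)\triangleq\sum_k\Gamma_kq_i(\xi_k)$ for $1\leqslant i\leqslant m$. Define the vector fields $X_i$ and the symplectic form $\Sigma$ on $\C^N$ by
$$X_{i,k}\triangleq\Gamma_k^{-1}\nabla^\perp_{\xi_k}Q_i,\qquad\Sigma(a,b)\triangleq\sum_k\Gamma_k\,a_k\wedge b_k .$$
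Then $\Sigma(X_i,\cdot)=-dQ_i$, and our assumptions give $dQ_i\,X_{i'}=0$ for all $i,i'$. In the moving frame, the vortices solve
\begin{equation}\label{pvb}
\dot\xi=X(\xi),\qquad X\triangleq X_0+\sum_{i=1}^m\beta_iX_i .
\end{equation}

Let $\xi$ be a $\mathtt T$-periodic solution along which $X_0,\dots,X_m$ are linearly independent. Denote by $V$ the space of $\mathtt T$-periodic solutions of $\dot\eta=DX(\xi)\eta$. It contains $V_0\triangleq\operatorname{span}\{X_0(\xi),\dots,X_m(\xi)\}$. Since the $Q_i$ are first integrals, the vector
$$\Theta\eta\triangleq\big(dQ_i(\xi)\eta\big)_{0\leqslant i\leqslant m}\in\R^{m+1}$$
does not depend on time for $\eta\in V$, and $V_0\subset\ker\Theta$.

\begin{definition}
The orbit $\xi$ is \emph{normal} if $\ker\Theta=V_0$.
\end{definition}

\begin{lemma}\label{auto}
The orbit is normal in each of the following cases: $V=V_0$; or $N=m+1$; or $m=0$ and the Floquet multiplier $1$ has algebraic multiplicity two.
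\end{lemma}

\begin{proof}
The first case is clear. The condition $\Theta\eta=0$ says that $\eta(0)$ is $\Sigma$-orthogonal to the isotropic space spanned by the $X_i(\xi(0))$. If $N=m+1$, this space is Lagrangian, so it contains $\eta(0)$. In the last case, the same argument applies inside the generalized eigenspace of the multiplier $1$, which is a symplectic plane.
\end{proof}

Let $P_V$ be the $L^2$-orthogonal projection onto $V$. For $\eta$ periodic, $c\in\Theta(V)$ and $\alpha\in\R^{m+1}$, set
\begin{equation}\label{defB}
\mathcal B(\eta,c,\alpha)\triangleq\Big(\dot\eta-DX(\xi)\eta-\sum_{i=0}^m\big(c_iX_i+\alpha_i\nabla Q_i\big)(\xi),\ P_V\eta\Big).
\end{equation}

\begin{lemma}\label{bordered}
If $\xi$ is normal, then $\mathcal B$ is an isomorphism from $C^1_{\rm per}\times\Theta(V)\times\R^{m+1}$ onto $C^0_{\rm per}\times V$.
\end{lemma}

\begin{proof}
By normality, $\dim\Theta(V)+m+1=\dim V$. Hence $\mathcal B$ is Fredholm of index zero. Suppose that $\mathcal B(\eta,c,\alpha)=0$. For $\eta'\in V$ we have $\Sigma(\eta',\dot\eta-DX(\xi)\eta)=\frac d{dt}\Sigma(\eta',\eta)$, and therefore
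$$\int_0^{\mathtt T}\Sigma\Big(\eta',\sum_i(c_iX_i+\alpha_i\nabla Q_i)(\xi)\Big)dt=0 .$$
Taking $\eta'=X_{i'}(\xi)$ gives $\sum_i\alpha_i\int\nabla Q_i\cdot\nabla Q_{i'}\,dt=0$ for all $i'$, so $\alpha=0$. A general $\eta'$ then gives $c\perp\Theta(V)$, so $c=0$. Finally $\eta\in V$ and $P_V\eta=0$, so $\eta=0$.
\end{proof}

\subsection{The period of a single vortex}

Let $\D$ be simply connected and bounded, $N=1$ and $\Gamma_1=\pi$. With the Robin function $\mathcal R(z)\triangleq2\pi K(z,z)$, the motion is $\dot\xi=\frac14\nabla^\perp\mathcal R(\xi)$, and the energy is $\lambda=\frac14\mathcal R$. We use two classical facts \cite{Gu}: $\Delta\mathcal R=4e^{2\mathcal R}$, and $\mathcal R\to+\infty$ at $\partial\D$. The next statement was expected in \cite{HHR}.

\begin{proposition}\label{period}
On any continuous family $(\xi_\lambda)_{\lambda\in[\lambda_*,\lambda^*]}$ of non-constant periodic orbits, with $\lambda_*<\lambda^*$, the derivative $\mathtt T'$ has finitely many zeros.
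\end{proposition}

\begin{proof}
A non-constant periodic orbit is a regular closed level curve of $\mathcal R$, so it has a neighborhood foliated by such curves. Extend the family to a maximal interval $(\lambda_-,\lambda_+)$. By the implicit function theorem $\mathtt T$ is analytic there, and it is enough to show that it is not constant.

The interior of each orbit lies in $\D$, and $\mathcal R$ is strictly subharmonic. Hence $\nabla\mathcal R$ points outwards along the orbit, and the enclosed area satisfies $A'(\lambda)=\mathtt T(\lambda)>0$.

Suppose that $\mathtt T$ is constant. Since $A\leqslant|\D|$, we get $\lambda_+<\infty$, so the orbits stay in a compact subset of $\D$. Along a sequence $\lambda_n\uparrow\lambda_+$, they converge uniformly to a $\mathtt T$-periodic solution. This limit is not an equilibrium, because $A(\lambda_n)$ increases. So it is a regular closed level curve, and the family extends beyond $\lambda_+$. This is a contradiction.
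\end{proof}

\section{Main results}

\subsection{Desingularization of the orbit}\label{setup}

Fix a normal orbit $\xi$. Rescaling time multiplies $\Gamma$, $\beta$ and $\omega$ by a common constant, so we assume here and in Section \ref{proof} that $\mathtt T=2\pi$. For Theorem \ref{thmB}, we allow $\Gamma$ and the $2\pi$-periodic orbit $\xi$ to depend analytically on a real parameter $\lambda$ near $0$. The spaces $V$ and $\Theta(V)$ always refer to $\lambda=0$. For a single orbit, $\lambda$ can be ignored.

We write $\T=\R/2\pi\mathbb Z$ and $\mathbf e=e^{\ii\theta}$. Brackets $\langle\cdot\rangle$ denote averages over the indicated angles, or over $(t,\theta)$ when there is no subscript. The parameters are $p=(\eps,\lambda,\varpi)$, with $\varpi\in[-1,1]^N$, and we set
\begin{equation}\label{freq}
g_k\triangleq\frac{\Gamma_k}\pi,\qquad\kappa_k\triangleq\frac{g_k}{\eps^2},\qquad\Omega_k\triangleq\frac{\kappa_k}2+\beta_*+\eps\varpi_k,\qquad\mathcal D_k\triangleq\partial_t+\Omega_k\pt .
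\end{equation}
The unknown is $u=(Z,\chi)$, close to $u_0\triangleq\big((\mathbf e,\dots,\mathbf e),0\big)$, where
$$Z=(Z_k):\T^2\to\C^N,\qquad\chi=(c,\alpha,\mu,\nu)\in\Theta(V)\times\R^{m+1}\times\R^N\times\R^N .$$
The curve $Z_k(t,\cdot)$ bounds a domain $O_k(t)$, whose centroid we call $\zeta_k(t)$. The $k$-th patch will be $\xi_k(t)+\eps O_k(t)$.

For a curve $Z$, introduce the single layer operator
$$S_Zb(\theta)\triangleq\big\langle\log|Z(\theta)-Z(\theta')|\,b(\theta')\big\rangle_{\theta'} .$$
By the divergence theorem, a patch of unit vorticity bounded by $Z$ induces the velocity $-S_Z\pt Z$ on its boundary. The rest of the velocity near the $k$-th core is described, in rescaled variables, by
\begin{align}
\phi_k(t,\cdot)&\triangleq(1+\eps c_0)\sum_{k'}\Gamma_{k'}\fint_{O_{k'}(t)}G_{kk'}\big(\cdot,\xi_{k'}(t)+\eps y\big)dy+\sum_{i=1}^m(\beta_i+\eps c_i)q_i,\nonumber\\
w_k(t,x)&\triangleq\frac{\nabla^\perp\phi_k(t,\xi_k+\eps x)-\dot\xi_k}\eps+\sum_{i=0}^m\alpha_i\nabla_{\xi_k}Q_i(\xi)+(\mu_k+\ii\nu_k+\ii\eps\varpi_k)x .\label{defw}
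\end{align}
The last two terms in \eqref{defw} are artificial. With $W_k\triangleq w_k(t,Z_k)$, the contour functional is
\begin{equation}\label{defF}
F_k\triangleq\mathcal D_kZ_k+\kappa_kS_{Z_k}\pt Z_k-W_k .
\end{equation}
We complete it with constraints on the areas, the centroids and the phases:
$$\mathcal C^1_k\triangleq\tfrac1\pi\langle|O_k|\rangle_t-1-\eps c_0,\qquad\mathcal C^2\triangleq P_V\zeta,\qquad\mathcal C^3_k\triangleq\Im\langle Z_k\bar{\mathbf e}\rangle,\qquad\mathcal F(p,u)\triangleq(F,\mathcal C).$$

We can write $F_k=\mathcal D_kZ_k-v_k(t,Z_k)$, where the total field has the form $v_k=\nabla^\perp\Psi_k+\mu_kx$. Here $\Psi_k$ is the sum of $\frac{\kappa_k}{2\pi}\int_{O_k}\log|x-y|dy$ and a smooth function. It follows that
\begin{equation}\label{wedge}
F_k\wedge\pt Z_k=\partial_tZ_k\wedge\pt Z_k+\pt\big[\Psi_k(t,Z_k)\big]-\mu_kZ_k\wedge\pt Z_k .
\end{equation}
Integrating in $\theta$, we obtain
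\begin{equation}\label{area}
\int_0^{2\pi}F_k\wedge\pt Z_k\,d\theta=\frac d{dt}|O_k|-2\mu_k|O_k| .
\end{equation}

\begin{proposition}\label{physical}
Let $Z$ be smooth, $\|Z-\mathbf e\|_{C^1}+|\chi|\leqslant\eps$, and $\eps$ small. Suppose that $\mathcal F(p,u)=0$ and $\nu+\eps\varpi=0$. Then $\mu=0$, $\alpha=0$, $|O_k(t)|=\pi(1+\eps c_0)$, and
$$\omega(t)=\sum_k\kappa_k\mathbf 1_{D_k(t)},\qquad D_k(t)\triangleq\xi_k(t)+\eps O_k(t),$$
is a weak solution of \eqref{eulerb} with $\beta_i$ replaced by $\beta_i^\eps\triangleq\beta_i+\eps c_i$.
\end{proposition}

\begin{proof}
Averaging \eqref{area} in time gives $\mu_k=0$. So $|O_k|$ is constant, and $\mathcal C^1=0$ gives its value. Consequently $(1+\eps c_0)\Gamma_k\fint_{O_k}=g_k\int_{O_k}$. The equation $F_k=0$ then says that the boundary point $\xi_k(t)+\eps Z_k(t,\theta+\Omega_kt)$ moves with the velocity
$$\nabla^\perp(\psi+\beta^\eps\cdot q)+f_k(t),\qquad f_k\triangleq\eps\sum_{i=0}^m\alpha_i\nabla_{\xi_k}Q_i(\xi),$$
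where $\psi$ is the stream function of $\omega$. It remains to prove that $\alpha=0$.

Put $q_0\triangleq\psi$, $\mathcal Q_0\triangleq\frac12\int\psi\omega$, and $\mathcal Q_i\triangleq\int q_i\omega$ for $i\geqslant1$. The transport formula and the symmetry of $G$ give
$$\frac d{dt}\mathcal Q_i=\sum_k\kappa_k\int_{D_k}\big(\nabla^\perp(\psi+\beta^\eps\cdot q)+f_k\big)\cdot\nabla q_i\,dx,\qquad0\leqslant i\leqslant m .$$
All the integrals $\int\omega\,\nabla^\perp q_{i'}\cdot\nabla q_i$ vanish. If exactly one of the indices is $0$, this follows from the invariance of $G$ after symmetrizing the double integral. If $\{i,i'\}=\{1,2\}$, it follows from $\int\omega=(1+\eps c_0)\sum_k\Gamma_k=0$. Thus only the terms containing $f_k$ remain.

The logarithmic self-interaction of $D_k$ does not contribute to $\int_{D_k}\nabla\psi$, by antisymmetry. Hence $\kappa_k\int_{D_k}\nabla q_i=\nabla_{\xi_k}Q_i(\xi)+O(\eps)$ for all $i$. Since $\mathcal Q_i$ is periodic, we find
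$$\sum_{i'=0}^m\alpha_{i'}\Big(\int_0^{2\pi}\nabla Q_{i'}(\xi)\cdot\nabla Q_i(\xi)\,dt+O(\eps)\Big)=0,\qquad0\leqslant i\leqslant m .$$
The Gram matrix is invertible, so $\alpha=0$.
\end{proof}

\subsection{General statement}

\begin{theorem}\label{main}
Let $\xi$ be a normal $\mathtt T$-periodic solution of \eqref{pvb}. There exist $\eps_0,C>0$ and a set $\mathscr E\subset(0,\eps_0)$ with the following properties.
\begin{enumerate}
\item For every $\eps<\eps_0$ and every interval $I\subset[\eps/2,\eps]$, we have $|I\setminus\mathscr E|\leqslant C\eps\,(|I|+\eps^3)$.
\item For $\eps\in\mathscr E$ there is $\beta^\eps$, with $|\beta^\eps-\beta|\leqslant C\eps^3$, for which \eqref{eulerb} has a $\mathtt T$-periodic weak solution
$$\omega(t)=\sum_{k=1}^N\frac{\Gamma_k}{\pi\eps^2}\mathbf 1_{\xi_k(t)+\eps O_k(t)},\qquad\big||O_k(t)|-\pi\big|\leqslant C\eps^3 .$$
The boundary $\partial O_k(t)$ is parametrized by a function $Z_k(t,\theta)$ which is analytic in both variables, with $\|Z_k-\mathbf e\|_{C^1}\leqslant C\eps^2$.
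\item If $V=V_0$, then $\beta^\eps=\beta$ and $|O_k(t)|=\pi$.
\item Suppose that $m=0$, $V=V_0$, and $\xi=\xi_0$ belongs to an analytic family of periodic orbits $\xi_\lambda$ with $\mathtt T'(0)\neq0$. Then there is an open interval $J\ni0$ such that, for every $\eps<\eps_0$, a solution as in 2 and 3 exists near $\xi_\lambda$ for all $\lambda\in J$ outside a set of measure at most $C\eps$.
\end{enumerate}
\end{theorem}

\section{Applications of Theorem \ref{main}}

\subsection{Periodic orbits in a fixed frame}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmC}]
Take $m=0$. The hypothesis of Theorem \ref{thmC} is normality, and for $N=1$ it holds by Lemma \ref{auto}. Summing part 1 of Theorem \ref{main} over dyadic intervals gives $|(0,\eps)\setminus\mathscr E|\leqslant C\eps^2$.

Part 1 also shows that $[\eps-\eps^3,\eps]$ contains a point $\eps'\in\mathscr E$ whenever $\eps$ is small. Take the solution attached to $\eps'$, and write $\eps'O_k=\eps\,(\eps'/\eps)O_k$. Since $\eps'/\eps=1+O(\eps^2)$, it has the required form.
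\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose the initial points on an analytic transversal, so that $\xi_\lambda$ is locally analytic in $\lambda$. The variational equation has the two independent solutions $\dot\xi_\lambda$ and $\partial_\lambda\xi_\lambda$, and
$$\partial_\lambda\xi_\lambda(t+\mathtt T)-\partial_\lambda\xi_\lambda(t)=-\mathtt T'(\lambda)\,\dot\xi_\lambda(t).$$
Hence $V=V_0$ wherever $\mathtt T'\neq0$. A compact set $J'$ on which $\mathtt T'\neq0$ is covered by finitely many intervals as in part 4 of Theorem \ref{main}. So, for $\eps$ small in terms of $J'$, the conclusion holds on $J'$ outside a set of measure $O(\eps)$. By Proposition \ref{period}, such sets $J'$ exhaust $[\lambda_*,\lambda^*]$ up to finitely many points. We conclude by letting $J'$ grow slowly as $\eps\to0$.
\end{proof}

\subsection{Integrable systems}

\begin{coro}\label{integrable}
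Consider a motion of point vortices with arbitrary non-zero circulations, which is not a relative equilibrium and is of one of the following types:
\begin{enumerate}
\item two vortices in a half-plane, periodic in a frame translating uniformly along the boundary;
\item two vortices in a disc, periodic in a frame rotating uniformly about the center;
\item three vortices in the plane with $\sum_k\Gamma_k=0$, periodic in a uniformly translating frame;
\item three vortices in the plane with $\sum_k\Gamma_k\neq0$, periodic in a frame rotating uniformly about the center of vorticity.
\end{enumerate}
Then the conclusions 1 and 2 of Theorem \ref{main} hold.
\end{coro}

By odd reflection, the first case desingularizes every leapfrogging orbit of two coaxial pairs, with any ratio of strengths. The theorem of \cite{HHM} covers most orbits of two equal pairs.

\begin{proof}
The fields $X_i$ are independent because the motion is not a relative equilibrium. In the first three cases $N=m+1$, and Lemma \ref{auto} applies.

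In the last case, take $q_1=\frac12|x|^2$, and put $\Gamma_{\rm tot}=\sum_k\Gamma_k$ and $P(\xi)=\sum_k\Gamma_k\xi_k$. Then $P=0$ on the orbit. Replace $K=0$ by $K(x,y)=\vartheta\,x\cdot y$, where $\vartheta\in\R$ is chosen so that $(\beta+\vartheta\Gamma_{\rm tot})\mathtt T\notin2\pi\mathbb Z$. This kernel satisfies our assumptions, and $\xi$ is still a solution.

Along \eqref{pvb} and along its variational equation, $\dot P=\ii(\beta+\vartheta\Gamma_{\rm tot})P$. So every $\eta\in V$ takes its values in $\ker P$. This is a four-dimensional symplectic space, in which $X_0$ and $X_1$ span a Lagrangian plane. As in Lemma \ref{auto}, the orbit is normal.

For the solution given by Theorem \ref{main}, the periodic function $\mathcal P=\int x\,\omega\,dx$ solves $\dot{\mathcal P}=\ii(\beta^\eps+\vartheta\int\omega)\mathcal P$. Hence $\mathcal P=0$ for small $\eps$. The added part $\vartheta\,x\cdot\mathcal P$ of the stream function therefore vanishes, and $\omega$ solves the Euler equations in the plane.
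\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We use the notation of Section \ref{setup}, and we drop the index $k$ when no confusion can arise.

\subsection{Functional setting}

For a function $f$ on $\T^n$ with Fourier coefficients $f_\ell$, and with $|\ell|=\sum|\ell_i|$, let
$$\|f\|_{\sigma,r}\triangleq\sum_\ell(1+|\ell|)^re^{\sigma|\ell|}|f_\ell|,\qquad\|f\|_\sigma\triangleq\|f\|_{\sigma,0} .$$
These are Banach algebra norms, invariant under complex conjugation, and $\|f\|_{\sigma-\delta,r}\leqslant C\delta^{-r}\|f\|_\sigma$ for $0<\delta\leqslant\min(\sigma,1)$. For $b=\sum b_{l,j}e^{\ii(lt+j\theta)}$ we also use the norm $[b]_\sigma\triangleq\sum e^{\sigma|l|}|b_{l,j}|$, which has no weight in $j$. A kernel $\mathcal K(t,\theta,\theta')$ is smoothing in $\theta$, in the sense that
\begin{equation}\label{smoothing}
\big\|\langle\mathcal K(t,\theta,\theta')\,b(t,\theta')\rangle_{\theta'}\big\|_\sigma\leqslant\|\mathcal K\|_\sigma[b]_\sigma .
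\end{equation}
The space $\mathcal X_\sigma$ of unknowns has the norm $|u|_\sigma\triangleq\|Z\|_{\sigma,2}+|\chi|$. The target space $\mathcal Y_\sigma$ of $\mathcal F$ has the norm $\|(E,e)\|_\sigma\triangleq\|E\|_\sigma+|e|$.

The divided difference of $h$ is
$$h^\sharp(t,\theta,\theta')\triangleq\frac{h(t,\theta)-h(t,\theta')}{e^{\ii\theta}-e^{\ii\theta'}} .$$
For $j\geqslant1$, $(e^{\ii j\theta})^\sharp$ is the sum of the monomials $e^{\ii(j_1\theta+j_2\theta')}$ with $j_1+j_2=j-1$ and $j_1,j_2\geqslant0$. For $j\leqslant-1$, it is minus the corresponding sum with $j_1,j_2\leqslant-1$. Hence $\|h^\sharp\|_{\sigma,1}\leqslant C\|h\|_{\sigma,2}$ for bounded $\sigma$. Moreover
\begin{equation}\label{SZ}
S_Zb=S_{\mathbf e}b+\langle R_Z\,b\rangle_{\theta'},\qquad R_Z\triangleq\Re\log\big(1+(Z-\mathbf e)^\sharp\big),
\end{equation}
where $S_{\mathbf e}1=0$ and $S_{\mathbf e}e^{\ii j\theta}=-\frac1{2|j|}e^{\ii j\theta}$ for $j\neq0$. We isolate the part of $F$ which is singular in $\eps$ by writing
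\begin{equation}\label{FN}
F=\partial_tZ+(\beta_*+\eps\varpi)\pt Z+\kappa\,\mathcal N(Z)-W,\qquad\mathcal N(Z)\triangleq\tfrac12\pt Z+S_Z\pt Z .
\end{equation}

\begin{lemma}\label{analytic}
There exist $\sigma_0,r_0\in(0,1)$ such that the following holds, uniformly in $\sigma\in[0,2\sigma_0]$, on the set where $|\eps|,|\lambda|\leqslant r_0$, $\varpi\in[-1,1]^N$ and $|u-u_0|_\sigma\leqslant r_0$.
\begin{enumerate}
\item $\mathcal N(Z_k)$, $W_k$ and $\mathcal C$ are real analytic functions of $(p,u)$ for the norm $\|\cdot\|_\sigma$, including at $\eps=0$. Their derivatives of each order are bounded.
\item Let $(h,\hat\chi)$ be a variation of $u$, and put $b_k\triangleq h_k\wedge\pt Z_k$. The variation of $w_k$ at a fixed point $x$, evaluated afterwards at $x=Z_k$, has the form
$$\hat w_k[b,\hat\chi]=\sum_{k'}\langle\mathcal K_{kk'}\,b_{k'}\rangle_{\theta'}+\mathcal K_k\hat\chi ,$$
where $\mathcal K_{kk'}(t,\theta,\theta')$ and $\mathcal K_k(t,\theta)$ have the property stated in 1. The variation of $\zeta_k$ has the same form.
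\item If $\|f\|_\sigma<\infty$ and $e\in V$, then $\mathcal B(\eta,c,\alpha)=(f,e)$ has a unique solution. It satisfies $\|\eta\|_{\sigma,1}+|c|+|\alpha|\leqslant C(\|f\|_\sigma+|e|)$ and depends analytically on $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\mathcal N$, expand the logarithm of \eqref{SZ} in the Banach algebra. For the other terms, write integrals over $O_k$ as
$$\int_Of=\int_0^1\!\!\int_0^{2\pi}f(\rho Z)\,\rho\,Z\wedge\pt Z\,d\theta\,d\rho .$$
The orbit is analytic in $(t,\lambda)$, and $G_{kk'}$ is analytic near $(\xi_k(t),\xi_{k'}(t))$. By the Cauchy estimates, if $\sigma_0$ is small, the Taylor coefficients of $G_{kk'}$ at this point grow at most geometrically in the norm $\|\cdot\|_{2\sigma_0}$. Thus $\nabla^\perp\phi_k(t,\xi_k+\eps Z_k)$ is a convergent power series in the Banach algebra, with a majorant independent of $\sigma$. At $\eps=0$ it equals $X_k(\xi)=\dot\xi_k$, so the division by $\eps$ in \eqref{defw} preserves analyticity. This proves 1.

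The variation of $\fint_Of$ is $|O|^{-1}\int_0^{2\pi}\big(f(Z)-\fint_Of\big)b\,d\theta$. In \eqref{defw} the function $f$ depends on $y$ only through $\eps y$, so the bracket is divisible by $\eps$. This gives 2.

For 3, first let $\lambda=0$. In the norms of the statement, $\mathcal B$ is still Fredholm of index zero, and it is injective by Lemma \ref{bordered}. That lemma bounds $\|\eta\|_0+|c|+|\alpha|$. The equation gives $\|\eta\|_{\sigma,1}\leqslant C(\|f\|_\sigma+\|\eta\|_\sigma+|c|+|\alpha|)$. Splitting the frequencies at $L$, we also have $\|\eta\|_\sigma\leqslant L^{-1}\|\eta\|_{\sigma,1}+e^{\sigma L}\|\eta\|_0$. Taking $L$ large gives the uniform bound. The case of small $\lambda$ follows by a Neumann series.
\end{proof}

The gradient of a harmonic function is antiholomorphic. Hence, at $\eps=0$,
\begin{equation}\label{w0}
w_k=\ii\beta_*x+s_k\bar x+\sum_{k'}B_{kk'}\zeta_{k'}+\sum_{i=0}^m\big(c_iX_{i,k}+\alpha_i\nabla_{\xi_k}Q_i\big)(\xi)+(\mu_k+\ii\nu_k)x .
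\end{equation}
Here $s_k(t)\in\C$ is the strain felt by the $k$-th vortex, and $B_{kk'}(t)\triangleq\Gamma_{k'}D_y\nabla_x^\perp G_{kk'}(\xi_k,\xi_{k'})$. The same coefficients appear in the variational equation:
\begin{equation}\label{DX}
\big(DX(\xi)\eta\big)_k=\ii\beta_*\eta_k+s_k\bar\eta_k+\sum_{k'}B_{kk'}\eta_{k'} .
\end{equation}

\subsection{Construction of an approximate solution}

In this subsection, $h_j(t)$ denotes the $j$-th Fourier coefficient of $h$ in $\theta$. We have $\mathcal N(\mathbf e)=0$. Let $\mathcal N'$ and $\mathcal N''$ be the first two derivatives of $\mathcal N$ at $\mathbf e$. By \eqref{SZ},
$$\mathcal N'h=\tfrac12\pt h+S_{\mathbf e}\pt h+\big\langle\ii e^{\ii\theta'}\Re h^\sharp\big\rangle_{\theta'} .$$
For $h=h_je^{\ii j\theta}$, the last term equals $\frac\ii2\bar h_je^{\ii(2-j)\theta}$ if $j\geqslant2$, it vanishes if $j\in\{0,1\}$, and it equals $-\frac\ii2h$ if $j\leqslant-1$. Therefore
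\begin{equation}\label{Nprime}
(\mathcal N'h)_j=\tfrac\ii2(j-1)h_j\quad(j\geqslant1),\qquad(\mathcal N'h)_j=\tfrac\ii2\big(jh_j+\bar h_{2-j}\big)\quad(j\leqslant0).
\end{equation}
Define the projection
$$\Pi h\triangleq(h_0+\bar h_2)+h_1\mathbf e .$$
Note that $h_0+\bar h_2$ is the variation of the centroid at the circle. By \eqref{Nprime}, $\Pi\mathcal N'=\mathcal N'\Pi=0$, and $\mathcal N'$ has a bounded inverse on $\ker\Pi$ in every norm $\|\cdot\|_\sigma$.

For complex constants $a_0,a_1$ with $a_1\neq0$, we have $\mathcal N(a_0+a_1Z)=a_1\mathcal N(Z)$. Differentiating gives $D\mathcal N(Z)[y_0+y_1Z]=y_1\mathcal N(Z)$. Differentiating again at $Z=\mathbf e$ and applying $\Pi$, we get
\begin{equation}\label{Nsecond}
\Pi\mathcal N''[y,h]=\Pi\big(y_1\mathcal N'h\big)\qquad\text{for }y=y_0+y_1\mathbf e .
\end{equation}

\begin{lemma}\label{approx}
For every integer $M\geqslant1$ there is
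$$u_\app(p)=u_0+\eps^2\sum_{n=0}^{M-1}\eps^nu^{(n)},\qquad u^{(n)}=(h^{(n)},\chi^{(n)}),$$
with $u^{(n)}\in\mathcal X_{\sigma_0}$ analytic in $(\lambda,\varpi)$, such that for small $\eps$
$$\|\mathcal F(p,u_\app)\|_{\sigma_0}\leqslant C\eps^M,\qquad\big\|\partial_p\big[\mathcal F(p,u_\app)\big]\big\|_{\sigma_0}\leqslant C\eps^{M-1}.$$
Its first term has the form
\begin{equation}\label{ellipse}
h^{(0)}=y_0^{(0)}(t)+y_1^{(0)}(t)\,\mathbf e+\frac{2\ii s(t)}g\,\bar{\mathbf e} .
\end{equation}
\end{lemma}

\begin{proof}
At $u=u_0$, the mean value property gives $\phi_k=\sum_{k'}\Gamma_{k'}G_{kk'}(\cdot,\xi_{k'})+\beta\cdot q$. So $w_k-\ii(\beta_*+\eps\varpi_k)x$ is antiholomorphic in $x$ and vanishes at $x=0$. It follows that $F(p,u_0)$ contains only negative modes. Thus $\Pi F(p,u_0)=0$ and $F(p,u_0)=-s\bar{\mathbf e}+O(\eps)$. Also $\mathcal C(p,u_0)=0$.

Insert $u=u_0+\eps^2(h,\chi)$ into \eqref{FN}. With $DW$ taken at $\eps=0$ and $u=u_0$, we obtain
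$$F=F(p,u_0)+g\mathcal N'h+\eps^2\Big(\partial_th+\beta_*\pt h+\tfrac g2\mathcal N''[h,h]-DW[h,\chi]\Big)+O(\eps^3).$$
Consequently the system
\begin{equation}\label{formal}
\big((1-\Pi)F,\ \eps^{-2}\Pi F,\ \eps^{-2}\mathcal C\big)=0
\end{equation}
is analytic at $\eps=0$. Write $h=y+z$, with $y=\Pi h=y_0+y_1\mathbf e$. At $\eps=0$, the first equation in \eqref{formal} is $g\mathcal N'z=s\bar{\mathbf e}$. By \eqref{w0}, \eqref{DX} and \eqref{Nsecond}, the other equations take the form
$$\mathcal M(y,\chi)+g\,\Pi(y_1\mathcal N'z)=\text{an expression in $z$ alone},$$
where the second term enters only the equation for $\Pi F$, and where, after reordering the components,
$$\mathcal M(y,\chi)\triangleq\Big(\mathcal B(y_0,c,\alpha),\ \ \dot y_1-\mu-\ii\nu,\ \ 2\Re\langle y_1\rangle_t,\ \ \Im\langle y_1\rangle_t\Big).$$
The operator $\mathcal M$ is invertible by Lemma \ref{analytic}.

We now solve \eqref{formal} order by order. At order zero, $z^{(0)}=2\ii s\,\bar{\mathbf e}/g$ by \eqref{Nprime}. Since $\Pi(y_1\mathcal N'z^{(0)})=0$ for every $y_1$, inverting $\mathcal M$ gives $(y^{(0)},\chi^{(0)})$. At order $n$, the first equation expresses $g\mathcal N'z^{(n)}\in\ker\Pi$ in terms of lower orders. The others express $\mathcal M(y^{(n)},\chi^{(n)})$ in terms of $z^{(n)}$ and lower orders, again because $\Pi(y_1^{(n)}\mathcal N'z^{(0)})=0$.

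Each step loses only finitely many derivatives, so all the $u^{(n)}$ belong to $\mathcal X_\sigma$ for every $\sigma<2\sigma_0$. After truncation, $\mathcal F(p,u_\app)$ is an analytic function of $p$ divisible by $\eps^M$. This gives the two estimates.
\end{proof}

\subsection{Structure of the linearized operator}

Let $\hat u=(h,\hat\chi)$ be a variation of $u$. For each $k$ we decompose
$$h=a\,\pt Z+b\,\mathbf n,\qquad\mathbf n\triangleq\frac{-\ii\,\pt Z}{|\pt Z|^2},\qquad a=\tau(h)\triangleq\frac{h\cdot\pt Z}{|\pt Z|^2},\qquad b=h\wedge\pt Z .$$
We call $a$ the tangential component and $b$ the transverse component. Set
\begin{equation}\label{defLL}
\mathbb L_k(b,\hat\chi)\triangleq\mathcal D_kb_k+\kappa_k\pt S_{Z_k}b_k-\hat w_k[b,\hat\chi]\wedge\pt Z_k .
\end{equation}

\begin{lemma}\label{triangular}
For smooth $u$ and $\hat u$, we have
\begin{align}
DF[a\,\pt Z,0]&=(\mathcal Da)\,\pt Z+a\,\pt F,\label{id1}\\
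DF[\hat u]\wedge\pt Z&=\mathbb L(b,\hat\chi)-2\mu b+\pt F\wedge h.\label{id2}
\end{align}
\end{lemma}

\begin{proof}
The variation $a\,\pt Z$ is a reparametrization, so it does not change the field $v$. Hence $v(t,Z)$ varies by $a\,\pt[v(t,Z)]$, while $\mathcal DZ$ varies by $(\mathcal Da)\pt Z+a\,\pt\mathcal DZ$. This is \eqref{id1}.

For \eqref{id2} we differentiate \eqref{wedge}. The left side gives $DF[\hat u]\wedge\pt Z+F\wedge\pt h$. On the right side we use
\begin{align*}
\partial_th\wedge\pt Z+\partial_tZ\wedge\pt h&=\partial_tb+\pt(\partial_tZ\wedge h),\\
h\wedge\pt Z+Z\wedge\pt h&=2b+\pt(Z\wedge h),\\
\nabla\Psi\cdot h&=-\nabla^\perp\Psi\wedge h .
\end{align*}
The stream function $\Psi$ is $C^1$ jointly in $x$ and in the variation parameter, and its logarithmic part varies at $x=Z$ by $\kappa S_Zb$. So the right side gives
$$\partial_tb+\pt\big[(\partial_tZ-v)\wedge h\big]-2\mu b+\kappa\,\pt S_Zb-\hat w[b,\hat\chi]\wedge\pt Z .$$
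Finally, $\partial_tZ-v=F-\Omega\,\pt Z$, so that $(\partial_tZ-v)\wedge h=F\wedge h+\Omega b$.
\end{proof}

We split $D\mathcal F(u)\hat u=\mathbf L\hat u+(\mathbf E\hat u,0)$, where
$$\mathbf E\hat u\triangleq a\,\pt F+\big(\pt F\wedge(b\,\mathbf n)-2\mu b\big)\mathbf n .$$
By \eqref{area}, $|\mu|\leqslant C\|F\|_0$. Hence
\begin{equation}\label{defect}
\|\mathbf E\hat u\|_{\sigma-\delta}\leqslant C\delta^{-1}\|\mathcal F(p,u)\|_\sigma\,|\hat u|_{\sigma-\delta} .
\end{equation}
In particular $\mathbf L=D\mathcal F(u)$ at an exact solution. By Lemma \ref{triangular}, the equation $\mathbf L\hat u=(E,e)$ is equivalent to the two systems
\begin{gather}
\mathbb L(b,\hat\chi)=E\wedge\pt Z,\qquad D\mathcal C^1\hat u=e^1,\qquad D\mathcal C^2\hat u=e^2,\label{transverse}\\
\mathcal Da=\tau\big(E-DF[b\,\mathbf n,\hat\chi]\big),\qquad D\mathcal C^3\hat u=e^3.\label{tangential}
\end{gather}
The first system does not involve $a$, because areas and centroids do not depend on the parametrization.

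From now on, $\beps$ is a small number and $p$ lies in the box
$$\mathcal O\triangleq[\beps/2,\beps]\times[-r_0,r_0]\times[-1,1]^N .$$
We consider states $u$ such that
\begin{equation}\label{close}
|u-u_\app(p)|_\sigma\leqslant\beps^3\qquad\text{for some }\sigma\in[\sigma_0/4,\sigma_0].
\end{equation}
Decompose the real function $b_k$ as
$$b_k=b_{k,0}(t)+\Re\big(\eta_k(t)e^{-\ii\theta}\big)+\sum_{|j|\geqslant2}\sum_lb_{k,l,j}e^{\ii(lt+j\theta)},$$
and decompose the right side of the first equation in \eqref{transverse} in the same way. Let $\mathbb L_0$ be the direct sum of the three blocks
$$(b_0,\hat\mu)\mapsto\big(\dot b_0-\hat\mu,\,2\langle b_0\rangle_t\big),\qquad(\eta,\hat c,\hat\alpha)\mapsto\mathcal B(\eta,\hat c,\hat\alpha),\qquad b_{k,l,j}\mapsto\ii\big(l+j\Omega_k-\tfrac{\kappa_k}2\operatorname{sgn}j\big)b_{k,l,j}.$$
We write $\mathbf b=(b,\hat c,\hat\alpha,\hat\mu)$. The norms $\|\mathbf b\|_\sigma$ and $[\mathbf b]_\sigma$ include the size of the last three entries.

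\begin{lemma}\label{blocks}
Under \eqref{close}, the left side of \eqref{transverse} equals
$$\mathbb L_0\mathbf b+\mathbb P\mathbf b+\big(\hat\nu\,Z\cdot\pt Z,0,0\big),\qquad\text{with}\quad\|\mathbb P\mathbf b\|_\sigma\leqslant C\beps\,[\mathbf b]_\sigma,\quad\|Z\cdot\pt Z\|_\sigma\leqslant C\beps^2 .$$
\end{lemma}

\begin{proof}
The multiplier $\hat\nu$ enters only through $-(\ii\hat\nu Z)\wedge\pt Z=\hat\nu\,Z\cdot\pt Z$, and $Z-\mathbf e=O(\beps^2)$. We now take $\hat\nu=0$. We call a term negligible if it obeys the bound claimed for $\mathbb P$.

The operator $\mathcal D+\kappa\,\pt S_{\mathbf e}$ is diagonal. On the modes $|j|\geqslant2$ it is the third block, and on the mode $0$ it is $\partial_t$. On the modes $\pm1$ it is $\partial_t+(\beta_*+\eps\varpi)\pt$. Up to a negligible term, it gives there $\Re\big((\dot\eta-\ii\beta_*\eta)e^{-\ii\theta}\big)$.

Next, $Z=\mathbf e+\eps^2h^{(0)}+O(\beps^3)$ in $\|\cdot\|_{\sigma,2}$, and $\bar{\mathbf e}^\sharp=-e^{-\ii(\theta+\theta')}$. So \eqref{SZ} and \eqref{ellipse} give
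$$\kappa\,\pt R_Z=-2\Re\big(s\,e^{-\ii(\theta+\theta')}\big)+O(\beps)\qquad\text{in }\|\cdot\|_\sigma .$$
We have $2\langle b\,\mathbf e\rangle_\theta=\eta$. Thus, by \eqref{smoothing}, the term $\kappa\,\pt\langle R_Zb\rangle_{\theta'}$ equals $-\Re(s\bar\eta e^{-\ii\theta})$ up to a negligible term.

By Lemma \ref{analytic} and \eqref{smoothing}, we may evaluate the remaining terms at $\eps=0$ and $u=u_0$, with a negligible error. There the centroid varies by $\eta$, and \eqref{w0} gives
$$\hat w_k\wedge\pt\mathbf e=\hat\mu_k+\Re\Big(\Big[\sum_{k'}B_{kk'}\eta_{k'}+\sum_i\big(\hat c_iX_{i,k}+\hat\alpha_i\nabla_{\xi_k}Q_i\big)(\xi)\Big]e^{-\ii\theta}\Big).$$
Likewise, $D\mathcal C^1\hat u$ and $D\mathcal C^2\hat u$ become $2\langle b_0\rangle_t$ and $P_V\eta$. Adding these contributions and using \eqref{DX}, we find the first two blocks.
\end{proof}

\subsection{Invertibility of the linearized operator}

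Let $\gamma\triangleq\Lambda\beps$, where $\Lambda\geqslant1$ is a large constant fixed below. Let $\mathcal G$ be the set of $p\in\mathcal O$ such that, for all $k$ and all $l\in\mathbb Z$,
\begin{equation}\label{dioph}
|l+j\Omega_k|\geqslant\frac\gamma{j^2}\quad(j\geqslant1),\qquad\Big|l+j\Omega_k-\frac{\kappa_k}2\Big|\geqslant\frac\gamma{j^2}\quad(j\geqslant2).
\end{equation}

\begin{proposition}\label{inverse}
There is an absolute constant $d$, independent of $M$, such that the following holds when $\Lambda$ is large and then $\beps$ is small. Let $p\in\mathcal G$ and assume \eqref{close}. For each $Y\in\mathcal Y_\sigma$, the equation $\mathbf L\hat u=Y$ has a solution $\mathbf TY$ with
$$|\mathbf TY|_{\sigma-\delta}\leqslant(\beps\delta)^{-d}\|Y\|_\sigma\qquad\text{for all }0<\delta\leqslant\sigma/2 .$$
Any solution in $\mathcal X_\sigma$ is equal to $\mathbf TY$.
\end{proposition}

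\begin{proof}
Write $Y=(E,e)$.

\emph{Step 1: the transverse system.} The first two blocks of $\mathbb L_0$ have bounded inverses. By \eqref{dioph}, the inverse of the third block costs at most a factor $\gamma^{-1}j^2$, which does not depend on $l$. Since $\sigma\geqslant\sigma_0/4$, we get
$$[\mathbb L_0^{-1}f]_\sigma\leqslant C\gamma^{-1}\|f\|_\sigma,\qquad\|\mathbb L_0^{-1}f\|_{\sigma-\delta}\leqslant C\gamma^{-1}\delta^{-2}\|f\|_\sigma .$$
By Lemma \ref{blocks}, $\mathbb L_0^{-1}\mathbb P$ has norm at most $C/\Lambda$ for $[\cdot]_\sigma$. We fix $\Lambda$ so that this is at most $\frac12$. Then $(\mathbb L_0+\mathbb P)\mathbf b=f$ has a unique solution with $[\mathbf b]_\sigma<\infty$, and $[\mathbf b]_\sigma\leqslant C\gamma^{-1}\|f\|_\sigma$. Using $\mathbf b=\mathbb L_0^{-1}(f-\mathbb P\mathbf b)$ once more, we recover the regularity in $\theta$:
$$\|\mathbf b\|_{\sigma-\delta}\leqslant C\gamma^{-1}\delta^{-2}\|f\|_\sigma .$$
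So, for any given $\hat\nu$, the system \eqref{transverse} has a unique solution $\mathbf b=\mathbf b^Y+\mathbf b^{\hat\nu}$. The two terms are linear in $Y$ and in $\hat\nu$ respectively, and
\begin{equation}\label{bnu}
\|\mathbf b^Y\|_{\sigma-\delta}\leqslant C\beps^{-1}\delta^{-2}\|Y\|_\sigma,\qquad\|\mathbf b^{\hat\nu}\|_{\sigma-\delta}\leqslant C\beps\,\delta^{-2}|\hat\nu| .
\end{equation}

\emph{Step 2: the choice of $\hat\nu$.} The first equation in \eqref{tangential} requires its right side to have zero average on $\T^2$, for each $k$. This is an affine system of $N$ equations for $\hat\nu\in\R^N$. To compute its linear part, take $Y=0$ and put $h=b^{\hat\nu}\mathbf n$. By \eqref{bnu} with $\delta=\sigma/2$,
$$\|h\|_{0,2}+|\hat c|+|\hat\alpha|+|\hat\mu|\leqslant C\beps|\hat\nu| .$$
Since $\kappa\|Z-\mathbf e\|_{0,2}=O(1)$, formula \eqref{FN} and Lemma \ref{analytic} give
$$DF[h,\hat\chi]=\kappa\,\mathcal N'h-\ii\hat\nu Z+O(\beps|\hat\nu|).$$
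Now $\pt Z/|\pt Z|^2=\ii\mathbf e+O(\beps^2)$, and $(\mathcal N'h)_1=0$ by \eqref{Nprime}. Hence $\langle\tau(\kappa\,\mathcal N'h)\rangle=O(\beps|\hat\nu|)$, and
$$\big\langle\tau\big(DF_k[h,\hat\chi]\big)\big\rangle=-\hat\nu_k+O(\beps|\hat\nu|).$$
The affine system therefore has a unique solution, with $|\hat\nu|\leqslant C\beps^{-3}\|Y\|_\sigma$.

\emph{Step 3: the tangential component.} By \eqref{dioph}, $\mathcal D_k$ is invertible on functions with zero average, at the cost of a factor $C\gamma^{-1}\delta^{-2}$ for a loss $\delta$ of analyticity. This determines $a_k$ up to a constant. The constant is fixed by the equation $D\mathcal C_k^3\hat u=e_k^3$, in which its coefficient is $\Im\langle\bar{\mathbf e}\,\pt Z_k\rangle=1+O(\beps^2)$.

We have used a fixed number of operations, each costing a fixed power of $\beps^{-1}$ and of $\delta^{-1}$. Sharing the loss $\delta$ among them gives the estimate, and the constants are absorbed by one more power of $\beps^{-1}$. The solution was unique at each step, which gives the last assertion.
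\end{proof}

\subsection{Construction of solutions and Cantor set measure}

We now fix $M\triangleq3d+10$, and then $\Lambda$ as in Proposition \ref{inverse}.

\begin{proposition}\label{newton}
If $\beps$ is small, then for each $p\in\mathcal G$ the equation $\mathcal F(p,u)=0$ has a solution $u(p)=u_\app(p)+\tilde u(p)$. For $p,p'\in\mathcal G$,
$$|\tilde u(p)|_{\sigma_0/2}\leqslant C\beps^{\,d+7},\qquad|\tilde u(p)-\tilde u(p')|_{\sigma_0/4}\leqslant C\beps^4|p-p'| .$$
\end{proposition}

\begin{proof}
Let $\delta_n\triangleq2^{-n-2}\sigma_0$ and $\sigma_{n+1}\triangleq\sigma_n-\delta_n$, so that $\sigma_n\downarrow\sigma_0/2$. Starting from $U_0=u_\app$, define
$$U_{n+1}\triangleq U_n-\mathbf T\mathcal F(p,U_n),\qquad e_n\triangleq\|\mathcal F(p,U_n)\|_{\sigma_n},$$
where $\mathbf T$ is taken at $U_n$. The second derivative of $\mathcal F$ in $u$ is $O(\beps^{-2})$. So, as long as \eqref{close} holds, Taylor's formula, \eqref{defect} and Proposition \ref{inverse} give
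$$|U_{n+1}-U_n|_{\sigma_{n+1}}\leqslant(\beps\delta_n)^{-d}e_n,\qquad e_{n+1}\leqslant(\beps\delta_n)^{-2d-3}e_n^2 .$$
Put $x_n\triangleq(\beps\delta_{n+1})^{-2d-3}e_n$. Since $\delta_n\delta_{n+2}=\delta_{n+1}^2$, we have $x_{n+1}\leqslant x_n^2$. By Lemma \ref{approx}, $x_0\leqslant C\beps^{\,M-2d-3}=C\beps^{\,d+7}$. The $n$-th increment is at most $x_n$, so the increments sum to at most $2x_0$. By induction \eqref{close} holds at every step, and $U_n$ converges in $\mathcal X_{\sigma_0/2}$ to a zero of $\mathcal F$. This proves the first estimate.

For the second, let $\widetilde{\mathcal F}(p,\tilde u)\triangleq\mathcal F(p,u_\app(p)+\tilde u)$. By Lemmas \ref{analytic} and \ref{approx}, for all $p$ in the convex set $\mathcal O$ and all $\sigma\leqslant\sigma_0$,
$$\|\partial_p\widetilde{\mathcal F}(p,\tilde u)\|_\sigma\leqslant C\big(\beps^{\,M-1}+\beps^{-3}|\tilde u|_\sigma\big).$$
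Let $\hat u=\tilde u(p')-\tilde u(p)$ and $\sigma=3\sigma_0/8$. Subtracting the two equations, we find
$$\|D\mathcal F(u(p))\hat u\|_\sigma\leqslant C\big(\beps^{-2}|\hat u|_\sigma^2+\beps^{\,d+4}|p-p'|\big).$$
At $u(p)$ we have $D\mathcal F=\mathbf L$. The last assertion of Proposition \ref{inverse}, and its estimate with $\delta=\sigma_0/8$, then give
$$|\hat u|_{\sigma_0/4}\leqslant C\big(\beps^{-d-2}|\hat u|^2_{3\sigma_0/8}+\beps^4|p-p'|\big).$$
By the Cauchy--Schwarz inequality,
$$|\hat u|_{3\sigma_0/8}^2\leqslant|\hat u|_{\sigma_0/4}\,|\hat u|_{\sigma_0/2}\leqslant C\beps^{\,d+7}|\hat u|_{\sigma_0/4}.$$
The quadratic term is therefore absorbed by the left side.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
\emph{Removal of the artificial rotation.} On $\mathcal G$, the component $\nu$ of $u(p)$ is $\nu_\app+\tilde\nu$. The first term is $\eps^2$ times an analytic function of $p$. The second is $O(\beps^4)$, with Lipschitz constant $O(\beps^4)$. By McShane's formula followed by a truncation, we extend each $\tilde\nu_k$ to $\mathcal O$ with the same two bounds.

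The map $\varpi\mapsto-\eps^{-1}\nu(\eps,\lambda,\varpi)$ sends $[-1,1]^N$ into itself. Its Lipschitz constant is $O(\beps)$ in $\varpi$ and $O(1)$ in $(\eps,\lambda)$. So it has a unique fixed point $\varpi(\eps,\lambda)$, whose Lipschitz constant is $O(1)$. Call $(\eps,\lambda)$ \emph{good} if $(\eps,\lambda,\varpi(\eps,\lambda))\in\mathcal G$.

For a good pair, $u(p)$ satisfies $\mathcal F=0$, $\nu+\eps\varpi=0$ and $|u-u_0|_{\sigma_0/2}\leqslant C\eps^2$. Proposition \ref{physical} then gives the solution described in part 2, with $\eps c=O(\eps^3)$. If $V=V_0$, then $\Theta(V)=\{0\}$ and $c=0$, which is part 3.

\emph{Measure estimate.} Fix $k$. We let either $\eps$ vary with $\lambda=0$, or, in the setting of part 4, $\lambda$ vary with $\eps$ fixed. In the latter case, the normalization of the period replaces $\Gamma_k$ by $\Gamma_k\mathtt T(\lambda)/2\pi$, and we choose $J$ so that $|\mathtt T'|$ is bounded below on it. In both cases we use $x\triangleq\kappa_k/2$ as the variable. We have $|dx/d\eps|\asymp\beps^{-3}$ in the first case and $|dx/d\lambda|\asymp\beps^{-2}$ in the second.

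By \eqref{freq}, $\Omega_k-x=\beta_*+\eps\varpi_k$ is then $\frac14$-Lipschitz in $x$ when $\beps$ is small. So the functions $j\Omega_k$ for $j\geqslant1$, and $j\Omega_k-x$ for $j\geqslant2$, have all their difference quotients between $j/4$ and $5j/4$.

Consider an interval of length $L$ in $x$. For a given $j$, each condition in \eqref{dioph} can fail for at most $2jL+3$ values of $l$. For each such $l$, it fails on a set of diameter at most $8\gamma j^{-3}$. The values of $x$ excluded by the $k$-th vortex thus have measure at most
$$2\sum_{j\geqslant1}(2jL+3)\,\frac{8\gamma}{j^3}\leqslant C\beps\,(L+1).$$

Now return to the original variables and sum over $k$. The values of $\eps$ in an interval $I\subset[\beps/2,\beps]$ for which $(\eps,0)$ is not good have measure at most $C\beps(|I|+\beps^3)$. Let $\mathscr E$ be the union of the good values over the small dyadic numbers $\beps=2^{-n}$. An interval contained in $[\eps/2,\eps]$ is covered by two dyadic blocks, so part 1 follows. In the setting of part 4, for any small $\eps$, the values of $\lambda\in J$ that are not good have measure at most $C\beps(|J|+\beps^2)\leqslant C\eps$. This proves part 4.
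\end{proof}

\end{document}
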